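\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dpr}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Asymptotic stability in the `abc' system]
{Asymptotic stability for subsonic traveling pulses of the Boussinesq `abc' system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
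We prove that every subsonic $\sech^2$ pulse of the Boussinesq `abc' system with $a=c=-b$ is asymptotically stable in the energy space, with convergence on cones $|x|<vt$, $v<1$. We also treat the ground states, which are not explicit, in the whole region $a,c\le -b<0$ and at all amplitudes. They are unique and nondegenerate, and they are orbitally stable or unstable according to the sign of the slope of the momentum. From the sonic speed down to the first maximum of the momentum, all but finitely many of them are asymptotically stable. When $a=c$, this range consists of all subsonic speeds.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The Hamiltonian Boussinesq model}
The subject of this paper is the long time behavior of solutions near the solitary waves of
\begin{equation}\label{abc}
\left|\begin{array}{l}
\eta_t+u_x+(\eta u)_x+au_{xxx}-b\eta_{xxt}=0,\\
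u_t+\eta_x+uu_x+c\eta_{xxx}-bu_{xxt}=0,
\end{array}\right.\qquad a,c<0<b,\quad x\in\R .
\end{equation}
This is the Hamiltonian case $b=d$ of the `abcd' systems of Bona, Chen and Saut \cite{BCS1,BCS2} for long water waves with elevation $\eta$ and horizontal velocity $u$. The quantity $\frac13-(a+2b+c)$ measures the surface tension.

Solitary waves of \eqref{abc} were constructed at all subsonic speeds by Chen, Nguyen and Sun \cite{CNS1,CNS2}. Bao, Chen and Liu \cite{BCL} constructed ground states and showed that they are even when $a,c\le-b$. Stability of \emph{sets} of small waves is proved in \cite{CNS1,CQS}. For individual large waves, Hakkaev, Stanislavova and Stefanov \cite{HSS} established the spectral stability of the explicit pulses of M.~Chen \cite{Ch}. De Laire, Goubet, Mart\'inez, Mu\~noz and Poblete \cite{dL} showed that a wave survives the passage over a slowly varying bottom. They assume nondegeneracy, Morse index one and a slope condition, which they check for explicit pulses.

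Much less is known about convergence as $t\to\infty$. Kwak, Mu\~noz, Poblete and Pozo \cite{KMPP} and Kwak and Mu\~noz \cite{KM} proved local decay of small solutions. Maul\'en and Mu\~noz \cite{MM2} recently proved asymptotic stability on bounded intervals, for part of the range of speeds, in the integrable Kaup--Broer--Kupershmidt case $b=c=d=0$; their paper also reviews earlier work on that case. For the good Boussinesq equation, see \cite{MM1} and Bae, Cuccagna, Del Santo and Maeda \cite{BCDM}. We know of no asymptotic stability result in the literature for a subsonic wave of \eqref{abc}. Radiation leaves such a wave in both directions, so the one-sided exponential weights of Pego and Weinstein \cite{PW} are not available.

Our aim is to prove asymptotic stability for the pulses of \cite{HSS}, and then to extend the stability theory to ground states for which there is no formula.

\subsection{The traveling wave solutions}
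Put $\alpha=-a$, $\gamma=-c$, $U=(p,q)=-(\eta,u)$, $F(U)=\frac12pq^2$, and
\[
D=1-b\p_x^2,\quad \cA=\diag(1-\gamma\p_x^2,1-\alpha\p_x^2),\quad
\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \Omega=\sigma D,\quad J=-\sigma\p_xD^{-1}.
\]
Then \eqref{abc} reads $U_t=J(\cA U-\nabla F(U))$. It is locally well-posed in $X=H^1(\R)\times H^1(\R)$, a solution continues as long as it is bounded in $X$, and the energy and momentum
\[
H(U)=\tfrac12\dpr{\cA U}{U}-\int F(U),\qquad P(U)=\tfrac12\dpr{\Omega U}{U}
\]
are conserved \cite{BCS2}. The symbols $\dpr{\cdot}{\cdot}$, $\|\cdot\|$ and $\perp$ refer to $L^2$. A traveling wave $\Phi(x-wt)$ solves
\begin{equation}\label{profile}
-K\Phi''+G\Phi=\nabla F(\Phi),\qquad
K=\begin{pmatrix}\gamma&-wb\\-wb&\alpha\end{pmatrix},\quad
G=\begin{pmatrix}1&-w\\-w&1\end{pmatrix}.
\end{equation}
It is \emph{subsonic} if $K$ and $G$ are positive definite. A \emph{ground state} is a nonzero solution in $X$ with the least value of $H-wP$. The symmetry $(q,x,w)\to(-q,-x,-w)$ allows us to consider ground states only for $w\ge0$.

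There are two families of explicit subsonic pulses \cite{Ch}. For $a=c=-b$ and $-\frac94<\eta_0<0$,
\begin{equation}\label{pulse}
(\eta,u)=\eta_0\Big(1,\pm\sqrt{\tfrac{3}{3+\eta_0}}\Big)\sech^2\Big(\frac{x-wt}{2\sqrt b}\Big),
\qquad w=\pm\frac{3+2\eta_0}{\sqrt{3(3+\eta_0)}} .
\end{equation}
With either sign, $w$ runs through $(-1,1)$. For $a=c<0$ and any $b>0$ there are the standing pulses
\begin{equation}\label{standing}
(\eta,u)=-\tfrac32\,(1,\pm\sqrt2)\sech^2\Big(\frac{x}{2\sqrt{\alpha}}\Big).
\end{equation}

\subsection{Notions of stability}
Linearization at $\Phi$ in the moving frame gives $f_t=JLf$, where
\[
L=\cA-w\Omega-F''(\Phi)=-K\p_x^2+G-F''(\Phi).
\]
We call an even subsonic wave $\Phi\in X$ \emph{regular} if $L$ has exactly one negative eigenvalue, counted with multiplicity, and $\ker L$ is spanned by $\Phi'$. Such a wave decays exponentially with all its derivatives. By the implicit function theorem for even functions, it extends to a family of regular waves which is analytic in $(\alpha,\gamma,b,w)$, also in Sobolev norms with a small exponential weight. We write $\Phi_w$ for the branch obtained by varying $w$, and $m(w)=P(\Phi_w)$.

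The dispersion relation and the least group velocity are
\[
\Lambda(k)=\frac{k\sqrt{(1+\alpha k^2)(1+\gamma k^2)}}{1+bk^2},\qquad v_*=\inf_{k\in\R}\Lambda'(k).
\]
If $\alpha,\gamma\ge b$, then $\Lambda(k)/k$ is nondecreasing for $k>0$, so $v_*=1$. If $\alpha=\gamma\le b$, then $v_*=(9\alpha-b)/(8b)$.

\begin{definition}\label{def}
A wave is \emph{orbitally stable} if all solutions starting sufficiently close to it in $X$ are global and remain in any prescribed neighborhood of the set of its translates. Otherwise it is \emph{orbitally unstable}.

A regular wave $\Phi$ of speed $w_0$, $|w_0|<v_*$, is \emph{asymptotically stable} if for each $v\in(|w_0|,v_*)$ there are $\delta_0,C>0$ with the following property. If $\delta=\|U(0)-\Phi\|_X\le\delta_0$, then $U$ is global, and there are a speed $w_+$ and a $C^1$ function $\xi$ such that
\begin{gather*}
|w_+-w_0|+\sup_{t\ge0}\|U(t)-\Phi(\cdot-\xi(t))\|_X\le C\delta,\qquad \lim_{t\to\infty}\xi'(t)=w_+,\\
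\lim_{t\to\infty}\|U(t)-\Phi_{w_+}(\cdot-\xi(t))\|_{H^1(|x|<vt)}=0 .
\end{gather*}
\end{definition}
No decay, parity or additional smoothness is required of the perturbation.

\subsection{Main results}
We begin with the explicit waves.

\begin{theorem}\label{T1}
Every pulse \eqref{pulse} is asymptotically stable. The standing pulses \eqref{standing} are orbitally stable for $0<b/|a|\le9$. They are asymptotically stable for all $b/|a|\in(0,9)$ outside a set with no accumulation point in $(0,9)$.
\end{theorem}

The next two theorems concern ground states of arbitrary amplitude.

\begin{theorem}\label{T2}
Let $a,c\le-b<0$.
\begin{enumerate}
\item For each $w\in[0,1)$ there is exactly one ground state $\Phi_w$, up to translations and, if $w=0$, the sign of $q$. Normalized to be even and positive, it is regular and analytic in $w$.
\item $\Phi_w$ is orbitally stable if $m'(w)<0$ and orbitally unstable if $m'(w)>0$.
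\item We have $m'<0$ near $w=1$. Let $w_*$ be the least number in $[0,1)$ such that $m'\le0$ on $(w_*,1)$. Then $\Phi_w$ is asymptotically stable for all but finitely many $w\in(w_*,1)$. If $w_*>0$, then $\Phi_w$ is orbitally unstable for $w$ slightly below $w_*$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T3}
Let $a=c\le-b<0$. Then the ground state is orbitally stable at every speed $|w|<1$, and asymptotically stable at all but finitely many of these speeds.
\end{theorem}

\noindent\textbf{Remark.} We do not know whether the exceptional sets are empty, except when $a=c=-b$. For $a\ne c$ we do not determine $w_*$, and we make no claim of asymptotic stability below it.

\smallskip
The nonlinear argument starts from a virial estimate on a large scale, in the tradition of Martel and Merle \cite{MaMe} and Kowalczyk, Martel and Mu\~noz \cite{KMM}. As in \cite{BCDM}, this estimate is closed by a linear bound. There the bound is Kato smoothing, obtained from resolvent estimates. Here a weaker bound suffices, which follows by compactness from the absence of embedded eigenvalues, with no study of resonances. For the pulses \eqref{pulse} we exclude these eigenvalues by showing that an eigenfunction would be a rational function of $e^{x/\sqrt b}$. For the other waves we use analytic continuation in a parameter, an idea that goes back to \cite{PW}. At $w=0$, \eqref{profile} is the system of second harmonic generation, for which uniqueness is due to Lopes \cite{Lo}.

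\section{Preliminaries}
Throughout, $C$ and $\kappa$ denote large and small positive constants.

\subsection{Some spectral properties of $JL$}
Let $\Phi$ be regular. We have
\begin{equation}\label{ids}
J\Omega=-\p_x,\quad L\Phi'=0,\quad L\p_w\Phi=\Omega\Phi,\quad m'=\dpr{\Omega\Phi}{\p_w\Phi},\quad \dpr{JLf}{\Omega\Phi}=0 .
\end{equation}
Eigenfunctions of $JL$ are sought in the complexification of $X$. We call $f\in X\setminus\{0\}$ a \emph{trapped mode} if, for some $\tau\in\R$ and $z\in\C$,
\begin{equation}\label{trap}
(i\tau-JL)f=z\Phi',\qquad f\perp\Phi',\quad f\perp\Omega\Phi .
\end{equation}

\begin{lemma}\label{lin}
\begin{enumerate}
\item If $m'<0$, then $\dpr{Lf}{f}\ge\kappa\|f\|_X^2$ for $f\perp\Phi',\Omega\Phi$, and all eigenvalues of $JL$ lie in $i\R$.
\item There is no trapped mode if and only if $m'\ne0$ and $JL$ has no eigenvalue in $i\R\setminus\{0\}$.
\item If $|w|<v_*$, then eigenfunctions with eigenvalue $i\tau\in i\R$, and trapped modes, decay exponentially with their derivatives. The rate is locally uniform in $\tau$ and in the parameters.
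\end{enumerate}
\end{lemma}

\begin{proof}
(1) The coercivity is the classical consequence of regularity and $\dpr{L^{-1}\Omega\Phi}{\Omega\Phi}<0$; see \cite{GSS}. If $JLf=\lambda f$ and $\Re\lambda\ne0$, then $f\perp\Omega\Phi$ and $\dpr{Lf}{f}=0$. Hence $f\in\C\Phi'$, and so $f=0$.

(2) For $\tau\ne0$, the map $f\mapsto f-z\Phi'/(i\tau)$ takes trapped modes to eigenfunctions. By \eqref{ids}, removing the component along $\Phi'$ takes eigenfunctions to trapped modes. For $\tau=0$, since $J$ is injective, \eqref{trap} says that $f=z\p_w\Phi$ and $zm'=0$.

(3) The eigenvalue problem is the system of two third order equations
\begin{equation}\label{ode}
i\tau\Omega f+(Lf)'=0 .
\end{equation}
Its limit at $\pm\infty$ has solutions proportional to $e^{ikx}$ when $k$ is a root of the sextic polynomial
\[
(1+bk^2)^2\,(\Lambda(k)+wk-\tau)(\Lambda(k)-wk+\tau).
\]
Since $\Lambda'\pm w\ge v_*-|w|>0$, exactly two roots are real, counting multiplicity. By continuity, the other four stay away from $\R$ locally uniformly. The coefficients of \eqref{ode} converge exponentially. So on each half-line the associated first order system is conjugate to its limit by a matrix tending to the identity (the conjugation lemma of \cite{MZ}). An $L^2$ solution therefore involves only nonreal roots.
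\end{proof}

\subsection{Right and left moving waves}
We identify Fourier multipliers with their symbols. Set
\begin{gather*}
E=\Big(\frac{1+\gamma k^2}{1+\alpha k^2}\Big)^{1/4},\qquad B_1=(1+\sqrt b\,\p_x)E,\qquad B_2=(1+\sqrt b\,\p_x)E^{-1},\\
y_\pm[f]=\frac{B_1f_1\pm B_2f_2}{\sqrt2},\qquad y[f]=(y_+[f],y_-[f]).
\end{gather*}
These operators preserve real functions, and
\begin{equation}\label{diag}
B_2^*B_1=B_1^*B_2=D,\qquad y_\pm[J\cA f]=\mp i\Lambda\, y_\pm[f].
\end{equation}
Let $\cM$ be the class of operators $\text{const}+n*{}$ with $e^{4\theta|x|}n\in L^1$. A symbol which is holomorphic and equal to $\text{const}+O(1/|k|)$ in a strip around $\R$ belongs to $\cM$ for small $\theta>0$, by the Paley--Wiener theorem. We fix $\theta$ so small that $\cM$ contains the entries of
\[
E^{\pm1},\quad B_j^{-1},\quad \p_xB_j^{-1},\quad D^{-1},\quad D^{-1}\cA,\quad J,\quad B_jJ,\quad i\Lambda-\tfrac{\sqrt{\alpha\gamma}}{b}\p_x,
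\]
and that the waves under consideration and their derivatives in $x$ and $w$ are $O(e^{-5\theta|x|})$. If $\zeta>0$ and $|\zeta'|\le4\theta\zeta$, then by Young's inequality operators in $\cM$ are bounded for the norm $\|\zeta f\|$, uniformly in $\zeta$. In particular,
\begin{equation}\label{equiv}
\|\zeta y[f]\|\simeq\|\zeta f\|+\|\zeta f'\| .
\end{equation}
We shall use the local norms
\[
|f|_0=\|e^{-\theta|x|}f\|,\qquad \|f\|_R^2=\int e^{-2|x|/R}(|f|^2+|f'|^2),\quad R\ge2/\theta .
\]

\subsection{Reduction of the theorems}
The first proposition contains all of the nonlinear analysis. It holds for all $a,c<0<b$.

\begin{proposition}\label{P1}
A regular wave is orbitally stable if $m'<0$ and orbitally unstable if $m'>0$. If $m'<0$, $|w|<v_*$ and there is no trapped mode, then it is asymptotically stable.
\end{proposition}

The next two deal with embedded eigenvalues.

\begin{proposition}\label{P2}
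For the pulses \eqref{pulse}, $JL$ has no eigenvalue in $i\R\setminus\{0\}$.
\end{proposition}

\begin{proposition}\label{P3}
Let $s\mapsto(\alpha,\gamma,b,w,\Phi)$ be an analytic family of regular waves with $|w|<v_*$, defined on an open interval $I$. The set $\cT$ of those $s$ for which there is a trapped mode is closed in $I$. If $m'\le0$ on an open interval $I_0\subset I$ and $\cT\cap I_0$ has an accumulation point in $I$, then $I_0\subset\cT$.
\end{proposition}

The last three concern ground states. Let $\cC$ be the set of nonzero solutions of \eqref{profile} in $X$ whose components are even, nonnegative, and nonincreasing on $(0,\infty)$.

\begin{proposition}\label{P4}
If $\alpha,\gamma\ge b$ and $0\le w<1$, then $\cC$ consists of a single wave $\Phi_w$, and part (1) of Theorem \ref{T2} holds.
\end{proposition}

\begin{proposition}\label{P5}
If $\alpha,\gamma\ge b$ and $\alpha+\gamma>2b$, then for $w$ close to $1$ the wave $\Phi_w$ has no trapped mode and $m'(w)<0$.
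\end{proposition}

\begin{proposition}\label{P6}
If $\alpha=\gamma\ge b$, then $m'<0$ on $[0,1)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Rescale $x$ and $t$ so that $\alpha=1$. By symmetry we take the upper signs. We first recall from \cite{HSS} why the pulses are regular. Let $Q=\frac32\sech^2(x/2)$, so that $Q-Q''=Q^2$. In both families $K=G$ and $\Phi=Qe$, where $e\in\R^2$ and $Ge=\nabla F(e)$. Thus
\begin{equation}\label{LQ}
L=G(1-\p_x^2)-QN,\qquad N=F''(e),\quad Ne=2Ge,\quad\det N<0 .
\end{equation}
The eigenvalues of $G^{-1}N$ are $2$ and some $-\mu<0$. Hence $L$ is congruent to the direct sum of $L_1=1-\p_x^2-2Q$ and $L_2=1-\p_x^2+\mu Q\ge1$, and $\Phi$ is regular.

For \eqref{pulse}, $m=\frac{16}5\eta_0^2\sqrt{3/(3+\eta_0)}$. Since $dm/d\eta_0<0<dw/d\eta_0$, we have $m'<0$. Lemma \ref{lin} and Propositions \ref{P1} and \ref{P2} give the first claim.

For \eqref{standing}, $e=(1,\sqrt2)$ and $\mu=1$. With $f=Q-bQ''$,
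\[
3m'=8\dpr{L_1^{-1}f}{f}+\dpr{L_2^{-1}f}{f}.
\]
We have $L_1^{-1}f=-Q+\frac12(b-1)xQ'$, $\int Q^2=6$, $\int Q'^2=\frac65$, $\int Q^3=\frac{36}5$ and $\int Q^4=\frac{324}{35}$. This gives\footnote{The first arXiv version of \cite{HSS} has $-\frac{12}{5}b$ in place of $-3b$, through a slip in collecting terms, and for that reason places the onset of instability below $9$.}
$\dpr{L_1^{-1}f}{f}=-\frac92-3b+\frac3{10}b^2$. So $m'$ is a convex quadratic function of $b$. At $b=0$, $3m'\le-36+6$. At $b=9$, write $f=3Q^2+g$ with $g=6Q^2-8Q$. Since $L_2Q=2Q^2$ and $L_2\ge1$,
\[
\dpr{L_2^{-1}f}{f}\le\tfrac92\textstyle\int Q^3+3\dpr{Q}{g}+\|g\|^2<45,
\]
whence $3m'<-57+45$. Thus $m'<0$ for $0<b\le9$. Apply Proposition \ref{P3} with $s=b$ and $I=I_0=(0,9)$, where $v_*>0$. At $b=1$ the wave is one of the pulses \eqref{pulse}, so $1\notin\cT$. Hence $\cT$ has no accumulation point in $(0,9)$, and Proposition \ref{P1} concludes the proof.
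\end{proof}

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3}]
Parts (1) and (2) of Theorem \ref{T2} follow from Propositions \ref{P4} and \ref{P1}. If $\alpha=\gamma=b$, then $\Phi_w$ is a pulse \eqref{pulse}, and part (3) was just proved. Otherwise, extend the branch to $I=(-\kappa,1)$ and take $I_0=(w_*,1)$. By Proposition \ref{P5}, $\cT$ omits a neighborhood of $1$. By Proposition \ref{P3}, $\cT\cap I_0$ has no accumulation point in $[w_*,1)$ either, so it is finite. Proposition \ref{P1} applies at the remaining points of $I_0$. If $w_*>0$, then $m'>0$ just below $w_*$, since the zeros of $m'$ are isolated. Theorem \ref{T3} now follows from Proposition \ref{P6}.
\end{proof}

\section{Proof of Proposition \ref{P1}}
Here $\Phi=\Phi_{w_0}$ and $L=L_{w_0}$, where $L_w$ is the operator attached to $\Phi_w$.

\subsection{Instability}
We use two results of Lin and Zeng \cite[Theorems 2.2 and 2.3]{LZ}. They apply when $J$ is anti-self-dual and $L$ is a bounded symmetric form, coercive on a subspace of finite codimension. First, the number of negative directions of $L$ equals $k_r+2k_c+2k_i+k_0$. Here $k_r$ and $k_c$ count, with algebraic multiplicity, the eigenvalues of $JL$ in $(0,\infty)$ and in the open first quadrant, $k_i$ is a nonnegative integer, and $k_0$ counts the nonpositive directions of $L$ on the generalized kernel of $JL$ modulo $\ker L$. Second, $e^{tJL}$ grows at most polynomially on an invariant complement of the generalized eigenspaces with $\Re\lambda\ne0$.

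Let $m'>0$. By \eqref{ids}, the generalized kernel is spanned by $\Phi'$ and $\p_w\Phi$, and $k_0=0$. So there is exactly one unstable eigenvalue $\lambda>0$, with a real eigenfunction $Y$, and $\|e^{tJL}\|_{X\to X}\le Ce^{\lambda t}$ for $t\ge0$. In the frame of speed $w_0$, the perturbation solves $\ve_t=JL\ve-J\nabla F(\ve)$, and $\|J\nabla F(\ve)\|_X\le C\|\ve\|_X^2$. If $\ve(0)=\delta Y$, Duhamel's formula gives
\[
\|\ve(t)-\delta e^{\lambda t}Y\|_X\le C(\delta e^{\lambda t})^2
\]
as long as $\delta e^{\lambda t}\le r$, where $r$ is small and independent of $\delta$. Since $Y\notin\R\Phi'$, the distance to the translates of $\Phi$ is at least $\kappa r-Cr^2>0$ when $\delta e^{\lambda t}=r$. This is orbital instability.

\subsection{Modulation and orbital stability}
From now on $m'(w_0)<0$. This step is standard \cite{GSS}. While $U$ is near the orbit, the implicit function theorem gives $C^1$ functions $\xi(t)$, $w(t)$ with
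\[
U(t,x+\xi(t))=\Phi_{w(t)}(x)+\ve(t,x),\qquad \ve\perp\Phi_w',\quad\ve\perp\Omega\Phi_w .
\]
Since $m(w)+P(\ve)$ is conserved, $|w(t)-w(0)|\le C(\|\ve(t)\|_X^2+\delta^2)$. Conservation of $H-w(0)P$ then gives $\dpr{L_w\ve}{\ve}\le C(\delta^2+\|\ve\|_X^3)$. By Lemma \ref{lin} and continuity, the solution is global and
\begin{equation}\label{orb}
\|\ve(t)\|_X+|w(t)-w_0|\le C\delta .
\end{equation}
The equation for $\ve$ is
\begin{equation}\label{eps}
\ve_t=J\cA\ve+\xi'\ve_x-J\nabla F(\ve)+g,\qquad
g=-JF''(\Phi_w)\ve+(\xi'-w)\Phi_w'-w'\p_w\Phi_w .
\end{equation}
Differentiate the orthogonality conditions. In the second one there is no term linear in $\ve$, by \eqref{ids}. We obtain
\begin{equation}\label{mod}
|\xi'-w|\le C|\ve|_0,\qquad |w'|\le C|\ve|_0^2,\qquad \|e^{2\theta|x|}y[g]\|\le C|\ve|_0 .
\end{equation}

\subsection{The virial estimate}
Fix $|w_0|<v<v_1<v_*$ and write $y=y[\ve]$.

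\begin{lemma}\label{vir}
There are $R_0,\delta_0,\kappa,C>0$ such that the following holds for $R\ge R_0$ and $\delta\le\delta_0$. Let $\vp(t,x)$ be a bounded $C^1$ function with
\[
\vp_x=\zeta^2,\quad\zeta>0,\quad|\zeta_x|\le\zeta/R,\quad|\vp_t-\xi'\vp_x|\le v_1\vp_x,\quad|\vp|\le M(1+|x|).
\]
Then $I(t)=\frac12\int\vp\,(y_+^2-y_-^2)=\int\vp\,B_1\ve_1\,B_2\ve_2$ satisfies
\[
I'\ge\kappa\|\zeta y\|^2-CM|y|_0|\ve|_0 .
\]
\end{lemma}

\begin{proof}
We compute with smooth solutions; the integrated inequality follows in general by approximation. For $s$ between $x$ and $x'$, the ratio $\zeta(s)^2/(\zeta(x)\zeta(x'))$ lies between $e^{-|x-x'|/R}$ and $e^{|x-x'|/R}$. Hence
\[
|\vp(x)-\vp(x')-(x-x')\zeta(x)\zeta(x')|\le|x-x'|\,(e^{|x-x'|/R}-1)\,\zeta(x)\zeta(x').
\]
By Young's inequality, every multiplier $T\in\cM$ therefore satisfies
\begin{equation}\label{comm}
[T,\vp]=\zeta\big(-iT'(k)+O_{L^2\to L^2}(R^{-1})\big)\zeta .
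\end{equation}
The same holds for $T=\p_x$, hence for $T=i\Lambda$. By \eqref{diag}, the time dependence of $\vp$ and the first two terms of \eqref{eps} contribute to $I'$
\[
\frac12\sum_\pm\dpr{[i\Lambda,\vp]y_\pm}{y_\pm}+\frac12\int(\vp_t-\xi'\vp_x)(y_+^2-y_-^2)
\ge\frac12\Big(v_*-v_1-\frac CR\Big)\|\zeta y\|^2 .
\]
Write $\nabla F=(F_1,F_2)$. By the first identity in \eqref{diag}, the term $-J\nabla F(\ve)$ contributes
\[
\sum_j\dpr{\p_xF_j(\ve)}{B_j^{-1}\vp B_j\ve_j}
=-2\int\vp_xF(\ve)+\sum_j\dpr{\p_xF_j(\ve)}{[B_j^{-1},\vp]B_j\ve_j},
\]
where we used $\ve\cdot\p_x\nabla F(\ve)=2\p_xF(\ve)$. This is $O(\delta\|\zeta y\|^2)$ by \eqref{equiv}, \eqref{orb} and \eqref{comm}. Finally, by \eqref{mod}, $g$ contributes $O(M|y|_0|\ve|_0)$.
\end{proof}

Take $\vp=\vp_R(x)=\int_0^xe^{-2|s|/R}ds$. Then $M=1$, $|I|\le CR\delta^2$ and $|y|_0\le\|\zeta y\|$. Integration gives, for all $T>0$,
\begin{equation}\label{v1}
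\int_0^T\|\ve\|_R^2\,dt\le C_0R\delta^2+C_0\int_0^T|\ve|_0^2\,dt .
\end{equation}
It is essential that $C_0$ does not depend on $R$.

\subsection{Closing the estimate}
\begin{lemma}\label{cpt}
Suppose that there is no trapped mode, and let $\mu>0$. If $R$ is large enough, then for all $f\in X$, $\tau\in\R$ and $z\in\C$,
\[
|f|_0^2\le\mu\|f\|_R^2+R\Big(|(i\tau-JL)f-z\Phi'|_0^2+|\dpr{f}{\Phi'}|^2+|\dpr{f}{\Omega\Phi}|^2\Big).
\]
\end{lemma}

\begin{proof}
Otherwise there are $R_n\to\infty$ and $f_n,\tau_n,z_n$ such that $|f_n|_0=1$, $\|f_n\|_{R_n}^2\le1/\mu$, and the three terms in parentheses tend to zero. A subsequence converges weakly in $H^1_{loc}$ to some $f$. Since $R_n\to\infty$, we have $f\in X$. As
\[
\int_{|x|>r}e^{-2\theta|x|}|f_n|^2\le e^{-\theta r}/\mu,
\]
Rellich's theorem gives $|f_n-f|_0\to0$. So $f\ne0$ and $f\perp\Phi',\Omega\Phi$. Next, $|JLf_n|_0\le C\|f_n\|_{R_n}$, so $|i\tau_nf_n-z_n\Phi'|_0$ is bounded. Since $f$ and $\Phi'$ are linearly independent, $(\tau_n,z_n)$ is bounded. Passing to the limit, we find that $f$ is a trapped mode.
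\end{proof}

By \eqref{orb}--\eqref{mod},
\[
|\ve_t-JL\ve-(\xi'-w)\Phi'|_0+|\dpr{\ve}{\Phi'}|+|\dpr{\ve}{\Omega\Phi}|\le C\delta\|\ve\|_R .
\]
For $T>2$, let $\chi(t)$ be a cutoff supported in $[0,T]$, equal to $1$ on $[1,T-1]$, with $|\chi'|\le2$. Apply Lemma \ref{cpt} at each frequency $\tau$ to the Fourier transforms in $t$ of $\chi\ve$ and $\chi(\xi'-w)$. Plancherel's theorem yields
\[
\int_0^T|\ve|_0^2\,dt\le(\mu+CR\delta^2)\int_0^T\|\ve\|_R^2\,dt+CR\delta^2 .
\]
Choose $\mu=1/(4C_0)$, then fix $R$, and then take $\delta_0$ small. With \eqref{v1} we conclude that
\begin{equation}\label{int}
\int_0^\infty\|\ve\|_R^2\,dt\le C\delta^2 .
\end{equation}
By \eqref{mod}, $w'$ is integrable, so $w(t)$ has a limit $w_+$. The function $|\ve|_0^2$ is integrable and has a bounded derivative, so it tends to zero. Hence $\xi'\to w_+$.

\subsection{Convergence in the cone}
Apply Lemma \ref{vir} once more, with
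\[
\vp(t,x)=\int_{-v_1}^{v_1}\vp_R(x+\xi(t)-st)\,ds .
\]
This function is bounded and inherits the hypotheses from $\vp_R$. By \eqref{int}, $\int_0^\infty\|\zeta y\|^2dt<\infty$. For $t\ge1$ we have $\zeta^2\ge\kappa/t$ on the set $|x+\xi(t)|\le v_1t$. In particular,
\begin{equation}\label{liminf}
\liminf_{t\to\infty}\|\ve(t)\|_{H^1(|x+\xi(t)|<v_1t)}=0 .
\end{equation}

To obtain a full limit we use the energy density $\mathsf e(U)=\frac12(p^2+\gamma p_x^2+q^2+\alpha q_x^2)-F(U)$. With $V=D^{-1}(\cA U-\nabla F(U))$ we have $U_t=-\sigma V_x$, and so
\[
\p_t\mathsf e(U)+\p_x\big(V_1V_2-bV_{1,x}V_{2,x}+\gamma p_xV_{2,x}+\alpha q_xV_{1,x}\big)=0 .
\]
In the moving frame $V=w\sigma\Phi_w+\tilde V$, where $\|\zeta\tilde V\|+\|\zeta\tilde V_x\|\le C\|\zeta y\|$. Let $0\le\chi\in C_c^\infty(-v_1,v_1)$ equal $1$ on $[-v,v]$, and put $\mathcal E(t)=\int\chi(x/t)\,\mathsf e(U)\,dx$. The support of $\chi'(x/t)$ is at distance at least $\kappa t$ from $\xi(t)$. Therefore
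\[
|\mathcal E'(t)|\le C\|\zeta y\|^2+Ce^{-\kappa t},\qquad t\ge1,
\]
and $\mathcal E$ has a limit. Since $|\ve|_0\to0$,
\[
\mathcal E(t)=H(\Phi_{w_+})+\int\chi\Big(\frac{x+\xi(t)}t\Big)\mathsf e(\ve)\,dx+o(1).
\]
By \eqref{orb}, $\mathsf e(\ve)\simeq|\ve|^2+|\ve_x|^2$. The last integral has a limit, which is zero by \eqref{liminf}. This proves Proposition \ref{P1}.\qed

\section{Proof of Propositions \ref{P2} and \ref{P3}}

\subsection{The explicit pulses}
Rescale so that $b=1$, and let $f$ be an eigenfunction with eigenvalue $i\tau\ne0$. By \eqref{ode} and \eqref{LQ},
\begin{equation}\label{fuchs}
(i\tau\sigma+G\p_x)(1-\p_x^2)f=(QNf)' .
\end{equation}
In the variable $s=e^x$ we have $\p_x=s\p_s$ and $Q=6s/(1+s)^2$. The only singular points of \eqref{fuchs} on the Riemann sphere are $0$, $-1$ and $\infty$. At each of them the equation reduces to a first order system with a simple pole.

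We claim that $f$ is a rational function of $s$. The exponents at $s=0$ are $1,1,-1,-1$ and two purely imaginary numbers. So, as in Lemma \ref{lin}, the solutions that are square integrable near $x=-\infty$ form a space of dimension two. On the other hand, \eqref{fuchs} has a formal solution $\sum_{n\ge1}f_ns^n$ for every $f_1\in\C^2$. Indeed, the matrix multiplying $f_n$ in the recursion is $(1-n^2)(i\tau\sigma+nG)$, which is invertible for $n\ge2$ since $G>0$. Formal power series solutions at a simple pole converge. Hence $f$ is one of these series, and it is holomorphic in $|s|<1$.

In the same way, $f$ is holomorphic in $|s|>1$ and vanishes at $\infty$. It also continues from the positive axis to $\C\setminus(-\infty,0]$. These three continuations agree on their overlaps, and their domains cover the sphere except for $s=-1$. Solutions grow at most like a power at a regular singular point. The claim follows, and $f$ has a single pole, at $s=-1$, of some order $n\ge1$.

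Near $x=i\pi$ we have $Q\sim-6(x-i\pi)^{-2}$ and $f\sim(x-i\pi)^{-n}e_1$ with $e_1\ne0$. The most singular terms of \eqref{fuchs} give
\[
n(n+1)Ge_1=6Ne_1 .
\]
The only positive eigenvalue of $G^{-1}N$ is $2$. So $n=3$ and $e_1\in\C e$. Thus $f$ is a cubic polynomial in $\tanh(x/2)=(s-1)/(s+1)$ which vanishes at $\pm1$ and has leading coefficient in $\C e$. In other words, $f=z\Phi'+Qe_0$ with $z\in\C$, $e_0\in\C^2$. Integrating \eqref{fuchs} over $\R$ gives $\int f=0$, so $e_0=0$. But then $Lf=0$, which contradicts $\tau\ne0$. This proves Proposition \ref{P2}.\qed

\subsection{Compactness of trapped modes}
Let $|w|<v_*$, let $f$ solve \eqref{trap}, and put $y=y[f]$. Then
\begin{equation}\label{ymode}
i\tau y_\pm=(\mp i\Lambda+w\p_x)y_\pm+y_\pm[g],\qquad g=-JF''(\Phi)f+z\Phi',\qquad z=\frac{\dpr{f}{LJ\Phi'}}{\|\Phi'\|^2}.
\end{equation}
By Lemma \ref{lin}(3), we may take the real part of the inner product with $xy_\pm$. This gives
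\begin{equation}\label{mourre}
\dpr{(\Lambda'\mp w)y_\pm}{y_\pm}=\mp2\Re\dpr{x\,y_\pm[g]}{y_\pm}.
\end{equation}
Since $\|x\,y[g]\|\le C|f|_0$, it follows that $\|f\|_X\le C|f|_0$, locally uniformly in the parameters.

Now let $s_n\in\cT$ tend to $s_0\in I$, and take trapped modes with $\|f_n\|_X=1$. A subsequence has a nonzero weak limit. As in Lemma \ref{cpt}, $(\tau_n,z_n)$ is bounded and the limit is a trapped mode. So $\cT$ is closed.

\subsection{Analytic continuation}
If $m'\equiv0$, then $\cT=I$. Otherwise the zeros of $m'$ are isolated. Let $s_n\in\cT\cap I_0$ tend to $s_0\in I$, with $s_n\ne s_0$. We may assume that $m'\neq0$ at $s_n$. Then there are eigenvalues $i\tau_n\ne0$, and by the previous step we may assume that $\tau_n\to\tau_0\in\R$.

Let $H^j_\theta$ be the space of $f$ with $\cosh(\theta x)f\in H^j(\R;\C^2)$. Take $\theta$ smaller than the distance from $\R$ to the nonreal roots of the sextic at $(s_0,\tau_0)$, and consider
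\[
T(s,\tau)=i\tau\Omega+\p_xL:\ H^3_\theta\to H^0_\theta .
\]
By the Paley--Wiener theorem, its constant coefficient part is injective with closed range of codimension two. The remaining part is compact. So $T$ extends to a holomorphic family of Fredholm operators near $(s_0,\tau_0)$ in $\C^2$. By Lyapunov--Schmidt reduction, the set $\mathcal Z$ where $T$ is not injective is the common zero set of finitely many holomorphic functions. By Lemma \ref{lin}(3), $\mathcal Z$ contains $(s_n,\tau_n)$ for large $n$.

Consequently $\mathcal Z$ contains an irreducible germ of a complex curve through $(s_0,\tau_0)$ which lies neither in $\{s=s_0\}$ nor in $\{\tau=0\}$. It has a Puiseux parametrization $s=s_0+t^j$, $\tau=\tau(t)\not\equiv0$. Thus $JL$ has a nonzero eigenvalue for every real $s\ne s_0$ near $s_0$. If also $s\in I_0$, then $m'<0$ at $s$, so this eigenvalue is imaginary by Lemma \ref{lin}(1), and $s\in\cT$.

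We have shown that the set of accumulation points of $\cT$ in $I_0$ is nonempty and open. It is also closed in $I_0$, so it equals $I_0$. This proves Proposition \ref{P3}.\qed

\section{Proof of Proposition \ref{P4}}
Inequalities between vectors are meant componentwise.

\subsection{Positivity and a priori bounds}
Put $K_0=K-bG=\diag(\gamma-b,\alpha-b)$. Both $K_0$ and $K^{-1}$ have nonnegative entries, and the eigenvalues of $K^{-1}K_0$ lie in $[0,1)$. We can write \eqref{profile} in either of the forms
\begin{equation}\label{coop}
D(K\Phi)=K_0\Phi+b\nabla F(\Phi),\qquad \Phi=\cG*\nabla F(\Phi).
\end{equation}
Here $\cG$ is the kernel of $(G-K\p_x^2)^{-1}=b\sum_{n\ge0}D^{-n-1}(K^{-1}K_0)^nK^{-1}$. Its entries are nonnegative and decay exponentially.

Let $\Phi=(p,q)\in\cC$. Testing \eqref{profile} with $\Phi$ gives $\int F(\Phi)>0$, so neither component vanishes identically. The kernel of $D^{-1}$ is a positive multiple of $e^{-|x|/\sqrt b}$. Hence \eqref{coop} implies
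\begin{equation}\label{signs}
\Phi>0,\quad D\Phi>0,\quad \Phi'<0\ \text{ on }(0,\infty),\quad K\Phi''(0)<0,\quad\Phi''(0)<0 .
\end{equation}
With $W(U)=\frac12GU\cdot U-F(U)$, we have $K\Phi''=\nabla W(\Phi)$ and $\frac12K\Phi'\cdot\Phi'=W(\Phi)$. At $x=0$ this gives $pq^2=p^2+q^2-2wpq$, and then
\[
2p\,\p_pW=p^2-q^2,\qquad q\,\p_qW=p(wq-p).
\]
Both quantities are negative by \eqref{signs}. Since $p=1+(p/q)^2-2wp/q$ at $x=0$, we obtain
\begin{equation}\label{top}
wq(0)<p(0)<q(0),\qquad 1-w^2<p(0)<2(1-w).
\end{equation}
Moreover, \eqref{coop} and $p\le2$ give $(D^{-1}q^2)(0)\le C$, and then $q(0)\le C+C(D^{-1}q^2)(0)\le C$. These constants are locally uniform in the parameters, including at $w=0$.

\subsection{The zero eigenvalue is simple}
The equation $LZ=0$ is equivalent to
\begin{equation}\label{Z}
bZ''=Z-\cN Z,\qquad\cN=K^{-1}(K_0+bF''(\Phi)).
\end{equation}
The entries of $\cN$ are nonnegative, and $\cN_{12}>0$. We need the following maximum principle.

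\smallskip
\noindent(MP)\quad\emph{If $Z$ solves \eqref{Z}, $Z(\infty)=0$, and $Z(x_0)\ge0$ for some $x_0>0$, then $Z\ge0$ on $[x_0,\infty)$.}
\smallskip

Let $\mathbf 1=(1,1)$. Since $\mathbf 1-K^{-1}K_0\mathbf 1=b(1-w)K^{-1}\mathbf 1>0$, there is $R$ such that $\cN\mathbf 1<\mathbf 1$ for $x\ge R$. Suppose that $x_0\ge R$ and that the minimum of both components on $[x_0,\infty)$ is $-t<0$, attained by $Z_j$. At that point $bZ_j''\le-t+t(\cN\mathbf 1)_j<0$, which is impossible. If $x_0<R$, take the least $t\ge0$ such that $Z-t\Phi'\ge0$ on $[x_0,R]$. By the first case, this inequality holds on $[x_0,\infty)$. If $t>0$, some component of $Z-t\Phi'$ is positive at $x_0$ and vanishes in $(x_0,R]$. This contradicts the strong maximum principle for $D$, and (MP) is proved.

Suppose now that $Z\in\ker L$ is real and not a multiple of $\Phi'$. We may assume that $Z$ is even or odd. On $(0,\infty)$ put $\rho_1=Z_1/p'$ and $\rho_2=Z_2/q'$. Apply (MP) to $Z-\max_j\rho_j(x_0)\,\Phi'$ and to $\min_j\rho_j(x_0)\,\Phi'-Z$. We see that the closed intervals with endpoints $\rho_1(x)$, $\rho_2(x)$ are nested and shrink as $x$ increases. None of them is a point, since otherwise $Z$ would be a multiple of $\Phi'$. Changing the sign of $Z$ if necessary, we have $\rho_1>\rho_2$ everywhere. Choose $\rho_0$ in all of these intervals. Then
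\[
\tilde Z=Z-\rho_0\Phi'\not\equiv0,\qquad \tilde Z_1\le0\le\tilde Z_2\quad\text{on }(0,\infty).
\]

If $Z$ is odd, we obtain the contradiction
\[
0=b\big[Z_1'p'-Z_1p''\big]_0^\infty=\int_0^\infty\cN_{12}\,p'q'(\rho_1-\rho_2)>0 .
\]
Suppose that $Z$ is even. Since $K\Phi''(0)<0$, there is $\vartheta\in(0,1)$ such that $\Xi=(0,q)-\vartheta\Phi$ satisfies $\Xi(0)\cdot K\Phi''(0)=0$. By \eqref{profile}, $L\Phi=-\nabla F(\Phi)$ and $L(0,q)=(-wDq-q^2,\,wDp)$. Thus
\[
L\Xi=\big(-wDq-(1-\tfrac\vartheta2)q^2,\ \ wDp+\vartheta pq\big).
\]
By \eqref{signs}, the first component is negative and the second is positive. Green's formula gives
\[
0<\int_0^\infty\tilde Z\cdot L\Xi=-\Xi(0)\cdot K\tilde Z'(0)=\rho_0\,\Xi(0)\cdot K\Phi''(0)=0,
\]
again a contradiction. Hence $\ker L$ is spanned by $\Phi'$ for every $\Phi\in\cC$.

\subsection{Uniqueness and the negative eigenvalue}\label{uniq}
We count the elements of $\cC$ by continuation in the connected parameter set $\{\alpha,\gamma\ge b>0,\ 0\le w<1\}$.

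By the implicit function theorem, each $\Phi\in\cC$ continues to a locally unique even solution in $H^2$ for nearby parameters. We check that the new solution, still called $\Phi$, lies in $\cC$. Fix a large $R$. By \eqref{signs} and $C^2$ closeness, $\Phi>0$ on $[0,R]$ and $\Phi'<0$ on $(0,R]$. By \eqref{coop}, its negative part $\Phi^-$ satisfies $\|\Phi^-\|_\infty\le C\sup_{|x|\ge R}|\Phi|\,\|\Phi^-\|_\infty$, so $\Phi^-=0$. The first case of (MP) then gives $\Phi'\le0$ on $[R,\infty)$.

Next, take $\Phi_n\in\cC$ for a convergent sequence of parameters. By the a priori bounds, a subsequence converges in $C^2_{loc}$ to a bounded solution which is monotone on $(0,\infty)$. It is nonzero by \eqref{top}. Its limit at infinity is a critical point of $W$ with $W=0$. This point is the origin, because $3W-U\cdot\nabla W=\frac12GU\cdot U$. By monotonicity, the $\Phi_n$ are uniformly small outside a fixed interval. With $\omega_j=\min(e^{\kappa|x|},j)$, \eqref{coop} now gives
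\[
\|\omega_j\Phi_n\|_\infty\le C\|\omega_j|\Phi_n|^2\|_\infty\le C+\tfrac12\|\omega_j\Phi_n\|_\infty .
\]
Letting $j\to\infty$, we obtain uniform exponential decay, and hence convergence in $H^2$ to an element of $\cC$.

It follows that the number of elements of $\cC$ is finite and independent of the parameters. Along each branch the kernel of $L$ remains one-dimensional, so the number of negative eigenvalues is constant too. At $\alpha=\gamma=b=1$, $w=0$, \eqref{profile} implies
\[
(1-\p_x^2+q/\sqrt2)(q-\sqrt2p)=0 .
\]
So $q=\sqrt2p$ and $p=Q$. This wave is regular by \eqref{LQ}. Therefore $\cC$ always consists of one regular wave, which depends analytically on the parameters.

\subsection{Ground states}
Consider the quotient $\int F(U)\big/\dpr{(G-K\p_x^2)U}{U}^{3/2}$. If it has a maximizer, then the ground states are exactly the maximizers, scaled so as to solve \eqref{profile}. Put $\beta=wb/\alpha\in[0,w]$ and $l=q-\beta p$. Then $F=\frac12p(l+\beta p)^2$, and the quadratic form equals
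\[
\int(\gamma-\alpha\beta^2)p'^2+\alpha l'^2+(1+\beta^2-2w\beta)p^2+l^2-2(w-\beta)pl .
\]
Replacing $p$ and $l$ by the symmetric decreasing rearrangements $p^*$, $l^*$ of $|p|$, $|l|$ does not increase the form and does not decrease $\int F$. Bounded sets of symmetric decreasing functions in $H^1$ are relatively compact in $L^3$. So a maximizer exists, and $\Phi_w$ is a ground state.

The rearrangement of any ground state is a ground state in $\cC$, so it is $\Phi_w$. The derivatives of $p^*$ and of $\alpha l^*=(K\Phi_w)_2$ are negative on $(0,\infty)$, by \eqref{coop}. The equality case of the P\'olya--Szeg\H o inequality \cite{BZ} shows that $|p|$ and $|l|$ are translates of $p^*$ and $l^*$. Equality in $\int F$ forces the two centers to agree, $p>0$, and $l>0$ unless $w=0$. This proves Proposition \ref{P4}.\qed

\section{Proof of Proposition \ref{P5}}
Put $\nu=\alpha+\gamma-2b>0$, $w=1-h^2$ and $\Phi_w(x)=h^2\Psi_h(hx)$.

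\subsection{The limit of the profiles}
We have $\Psi_h=\cG_h*\nabla F(\Psi_h)$, where $\cG_h$ has symbol $h^2(G+h^2k^2K)^{-1}$. Note that
\[
\det(G+k^2K)=(\alpha\gamma-w^2b^2)k^4+(\alpha+\gamma-2w^2b)k^2+1-w^2,\qquad\alpha\gamma>b^2 .
\]
By partial fractions, the symbol of $\cG_h$ equals
\[
\frac{M_1}{k^2+\mu_1}+\frac{h^2M_2}{h^2k^2+\mu_2},\qquad
M_1\to\frac1\nu\begin{pmatrix}1&1\\1&1\end{pmatrix},\quad\mu_1\to\frac2\nu,\quad\mu_2\to\frac{\nu}{\alpha\gamma-b^2},
\]
with $M_2$ bounded as $h\to0$. So $\cG_h$ converges, and $\cG_h'$ is bounded, in $L^1(e^{\kappa|x|}dx)$. By \eqref{top}, $\Psi_h(0)\to(2,2)$. Hence the $\Psi_h$ are bounded and equicontinuous. Every limit has the form $(S,S)$, where $S$ is even, $S(0)=2$, and $2S-\nu S''=\frac32S^2$. Thus
\[
S=2\sech^2(x/\sqrt{2\nu}).
\]
As in Section \ref{uniq}, monotonicity gives uniform exponential decay of $\Psi_h$. The same follows for all derivatives from $\Psi_h'=\cG_h'*\nabla F(\Psi_h)$. So $\Psi_h\to(S,S)$ with all derivatives, in norms with a fixed exponential weight. In particular, $0<m(w)\le Ch^3$. If there are no trapped modes for small $h$, then $m'$ does not vanish near $w=1$, and so it is negative there.

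\subsection{The limit of the trapped modes}
Suppose that trapped modes $f$ exist along a sequence $h\to0$. In \eqref{ymode} write
\[
f(x)=\tilde f(hx),\quad y_\pm(x)=Y_\pm(hx),\quad y_\pm[g](x)=h^3\Gamma_\pm(hx),\qquad\|\tilde f\|_X=1 .
\]
In the rescaled variable, $L=G-h^2K\p_x^2-h^2F''(\Psi_h)$ and $J\Phi'=-h^4(1-bh^2\p_x^2)^{-1}\sigma\Psi_h''$. By \eqref{profile}, $G\sigma\Psi_h=\sigma G\Psi_h=O(h^2)$ in every Sobolev norm. So $LJ\Phi'=O(h^6)$, while $\Phi'=h^3\Psi_h'$. It follows that $z$ is bounded. Rescaled operators of class $\cM$ are uniformly bounded in the weighted norms. Hence $\|e^{2\theta|x|}\Gamma_\pm\|\le C$ for a fixed small $\theta$.

Since $(\Lambda(k)/k)^2\ge1+\nu k^2/(1+bk^2)$ and $\Lambda'(k)\ge\Lambda(k)/k$, we have
\[
\frac{\Lambda'(hk)\mp w}{h^2}\ge\kappa\,\frac{1+k^2}{1+bh^2k^2},\qquad\frac{\Lambda'(hk)+w}{h^2}\ge\frac1{h^2}.
\]
Therefore \eqref{mourre} gives
\[
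1+h^{-2}\|Y_-\|^2\le C\big(|Y_+|_0+|Y_-|_0\big)\le C .
\]
Also $Y_\pm=(\tilde f_1\pm\tilde f_2)/\sqrt2+O_{L^2}(h)$. So along a subsequence, $z$ converges and $\tilde f\rightharpoonup(\phi,\phi)$ in $X$, with $\phi\ne0$ and $\phi\perp S,S'$. The equation for $Y_+$ is
\[
i\tau h^{-3}Y_+=ih^{-3}\big(whk-\Lambda(hk)\big)Y_++\Gamma_+ .
\]
Here $\Lambda(k)=k+\frac\nu2k^3+O(k^5)$ and $\sqrt2\,\Gamma_+\rightharpoonup3(S\phi)'+2zS'$. The right side thus converges in distributions. Since $\phi\ne0$, $\tau h^{-3}$ has a finite limit $\tau_0$, and
\[
i\tau_0\phi=-\tfrac12(\cL\phi)'+zS',\qquad\cL=2-\nu\p_x^2-3S .
\]
In particular, $\phi$ lies in every $H^j$.

We finish with Martel's virial identity for the dual linearized KdV equation \cite{Ma}. The function $\psi=\cL\phi$ solves $\cL\psi'=-2i\tau_0\psi$. Write $\psi=S\chi$. Since $\cL(S'\chi)=-\nu(2S''\chi'+S'\chi'')$, integration by parts gives
\[
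0=\Re\dpr{\cL\psi'}{S'\chi}=\frac{3\nu}2\int(S'^2-SS'')|\chi'|^2 .
\]
The boundary terms vanish because $S'/S$ and its derivatives are bounded. As $\log S$ is strictly concave, $\chi$ is constant. Now $\cL(S+\frac12xS')=-2S$ and $\phi\perp S'$, so $\phi$ is a multiple of $S+\frac12xS'$. But $\dpr{S+\frac12xS'}{S}=\frac34\|S\|^2$ and $\phi\perp S$. Hence $\phi=0$, a contradiction. This proves Proposition \ref{P5}.\qed

\section{Proof of Proposition \ref{P6}}
Rescale so that $\alpha=\gamma=1\ge b$. In this section vectors are written in the coordinates $r=p+q$, $s=q-p$, which doubles all inner products. In these coordinates $\Omega=\diag(D,-D)$, and $G-K\p_x^2=\diag(\ell_+,\ell_-)$ with $\ell_\pm=1\mp w-(1\mp wb)\p_x^2$. The profile solves
\begin{equation}\label{rs}
\ell_+r=\tfrac18(r+s)(3r-s),\qquad\ell_-s=\tfrac18(r+s)(r-3s),\qquad|s|<r .
\end{equation}

\subsection{The shape of the wave}
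Put $t=s/r$. We claim that $0\le t\le\frac15$. The lower bound follows from $(\ell_-+\frac38(r+s))s>0$. For the upper bound, put $\mu_\pm=(1\mp w)/(1\mp wb)$, so that $\mu_+\le1\le\mu_-$. At points where $r<5s$,
\[
(\mu_+-\p_x^2)(r-5s)\ge\frac{r+s}8\Big(\frac{3r-s}{1-wb}-\frac{5(r-3s)}{1+wb}\Big)>0 .
\]
Indeed, the bracket is positive if $r\le3s$, and it is at least $14s-2r$ otherwise. So $r-5s$ has no negative minimum, and the claim holds.

Write $r(x)=(1-w)\varrho(\sqrt{\mu_+}\,x)$. Then $\varrho-\varrho''=n\varrho^2$, where $n=\frac18(1+t)(3-t)$ lies between $\frac38$ and $\frac38\lambda$, with $\lambda=\frac{28}{25}$. Regard $n$ as a function of $\varrho$, and let $\varrho_0=\varrho(0)$. The first integral is
\[
\varrho'^2=\varrho^2-2\int_0^\varrho n(z)z^2dz,\qquad\varrho_0^2=2\int_0^{\varrho_0}n(z)z^2dz .
\]
Hence $|\varrho'|\le\varrho$ and $\varrho_0\le4$. With $\omega=\varrho/\varrho_0$, the ratio of the two integrals is at most $\lambda\omega^3/(\lambda\omega^3+1-\omega^3)$. Therefore
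\[
\frac{\varrho'^2}{\varrho^2}\ge(1-\omega)\,\frac{1-(\lambda-1)\omega(1+\omega)}{1+(\lambda-1)\omega^3}\ge\frac{3-2\lambda}{\lambda}(1-\omega)\ge\frac23(1-\omega).
\]
Integration gives $\varrho(x)\le4\sech^2(x/\sqrt6)$.

\subsection{A bound for $L^{-1}$}
The eigenvalues of the P\"oschl--Teller operator $1-\p_x^2-4\sech^2(x/\sqrt6)$ are $1-\frac16(j_0-j)^2$ for integers $0\le j<j_0=\frac12(\sqrt{97}-1)$. The eigenfunctions have the parity of $j$. Since $(j_0-2)^2<6$, comparison shows that $\ell_+-r$ has at most one negative direction on even functions. As quadratic forms,
\[
L=\diag(\ell_+,\ell_-)-\frac r8\begin{pmatrix}6+2t&2-2t\\2-2t&-2-6t\end{pmatrix}\ge\diag(\ell_+-r,\ \ell_-).
\]
We deduce that for even $g=(0,\rho)\ne0$,
\begin{equation}\label{Linv}
\dpr{L^{-1}g}{g}\le A:=\dpr{\ell_-^{-1}\rho}{\rho}.
\end{equation}
Indeed, by the Cauchy--Schwarz inequality, the form $\dpr{LY}{Y}-\dpr{g}{Y}^2/A$ is at least $\dpr{(\ell_+-r)Y_1}{Y_1}$. So it has at most one negative direction on even functions. If \eqref{Linv} failed, $L^{-1}g$ would be one such direction. Since $L$ is positive on $L^{-1}g$, it would also have an even negative direction in $g^\perp$. This would be a second negative direction of the form, orthogonal to the first with respect to the form.

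\subsection{The slope of the momentum}
Let $\beta=b(1-w)/(1-wb)\in(0,b]$ and $Z=-\Phi-\frac12(1-\beta)x\Phi'$. From $L\Phi=-\nabla F(\Phi)$ and $L(x\Phi')=-2K\Phi''$ we get
\[
LZ=G\Phi-\beta K\Phi''=(1-w)\Omega\Phi+g,\qquad g=\big(0,\,2(s-\beta s'')\big).
\]
Since $2m'=\dpr{L^{-1}\Omega\Phi}{\Omega\Phi}$ in the present coordinates,
\[
2(1-w)^2m'=(1-w)\dpr{Z}{\Omega\Phi}-\dpr{Z}{g}+\dpr{L^{-1}g}{g}.
\]
For a decaying function $f$ and a constant $\beta_1$,
\[
\big\langle f+\tfrac12(1-\beta)xf',\,f-\beta_1f''\big\rangle=\tfrac{3+\beta}4\|f\|^2+\tfrac{5-\beta}4\beta_1\|f'\|^2 .
\]
We use this for the first two terms. For the third we use \eqref{Linv} and $1-\beta\p_x^2\le D\le\ell_-$. The result is
\[
2(1-w)^2m'\le-\tfrac34(1-w)\|r\|^2+\big(\tfrac54+\tfrac52+4\big)\dpr{Ds}{s}.
\]
Finally, by \eqref{rs} and $|\varrho'|\le\varrho$,
\[
\dpr{Ds}{s}\le\dpr{\ell_-s}{s}\le\max_{0\le t\le1/5}\frac{t(1-3t)}{3-t}\,\dpr{\ell_+r}{r}\le\frac1{30}\cdot2(1-w)\|r\|^2 .
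\]
Hence $2(1-w)m'\le\big(\frac{31}{60}-\frac34\big)\|r\|^2<0$. This proves Proposition \ref{P6}.\qed

\end{document}
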